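\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[authoryear]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Prob}{\mathrm{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\sinc}{sinc}

\title{\bf On the Tail Probabilities of Permutation Statistics\\ under Limited Independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Linear permutation statistics include sample totals, linear rank statistics and differences of means in randomized experiments. Their distribution theory assumes a uniformly random permutation. We ask how much of it survives when the permutation is only $k$-wise uniform, meaning that any $k$ units are placed as they would be under complete randomization. We prove that every tail probability $p$ of every such statistic changes by at most
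$Cp\sqrt{\log(e/p)/k}+C\exp(-ck/\log^2k)$.
The constants are absolute, and there is no condition on the scores, the population size or the stratification. The Kolmogorov distance is therefore $O(k^{-1/2})$, and tail probabilities that are almost exponentially small in $k$ are preserved with small relative error. Examples show that the first term has the optimal order and that the second is optimal apart from the logarithms in its exponent. The same bound holds for sums of $k$-wise independent variables with arbitrary distributions. We apply the results to permutation $p$-values and restricted randomization.
\end{abstract}

\section{Introduction}

Randomization inference often rests on a sum $S=\sum_i a_{i,\pi(i)}$, where $(a_{ij})$ is a fixed array and $\pi$ is a uniformly random permutation. Normal approximations for this sum go back to \citet{hoeffding51}, with a Berry--Esseen bound due to \citet{bolthausen84}. A restricted design, or a short reference list of permutations, may reproduce only the joint placement of any $k$ units. Such $k$-wise uniform families can be far smaller than the symmetric group: for $n$ units, families of size $n^{O(k)}$ exist \citep{klp17}; see also \citet{al13}. They give the correct first $k$ moments of $S$, but tests and intervals need its distribution. \citet{chen26} asks how much low-order inclusion probabilities reveal about a sampling distribution, and shows that agreement with simple random sampling through the second order does not preserve asymptotic normality.

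Existing positive answers concern independent variables. For weighted sums of fair signs, \citet{dgjsv10} prove that $k=O(\varepsilon^{-2}\log^2(1/\varepsilon))$ determines every tail probability within $\varepsilon$, and \citet{bgp12} give a nearly matching lower bound. \citet{gowz10} treat other product distributions under moment conditions. \citet{dkn10} treat quadratic forms in signs, and \citet{dk26} obtain nearly optimal bounds for polynomials in Gaussian variables. These guarantees are additive, so they say little about a tail probability below $k^{-1/2}$. Chernoff-type inequalities under limited independence \citep{sss95} reach further into the tail, but they give upper bounds and do not approximate the actual probability.

Permutations add two difficulties. The summands are dependent, and the entries of an arbitrary array can lie on any number of scales, so that $S$ need not be close to normal and its moments can be dominated by very rare events. To our knowledge, it has been open whether an order $k$ that depends only on the desired accuracy suffices for all arrays. We prove that it does, find the optimal order, and give an error bound that shrinks with the tail probability. We are not aware of an earlier relative-error bound of this kind even for arbitrarily weighted fair signs.

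Section~\ref{method} develops two estimates and combines them into the main theorem. Section~\ref{sharp} examines its sharpness, and Section~\ref{application} gives consequences for tests, designs and independent sums. Section~\ref{discussion} lists what remains unresolved.

\section{Methodology}
\label{method}

Let a finite population be divided into strata $U_1,\dots,U_H$ of sizes $n_1,\dots,n_H$. Let $G$ be the group of permutations that map each stratum to itself, and let $\pi$ be uniform on $G$. The case $H=1$ is the full symmetric group. A \emph{cell} is a pair $(i,j)$ from one stratum. Given a real number $a_{ij}$ for every cell, define
\[
S(g)=\sum_i a_{i,g(i)},\qquad g\in G .
\]
A random element $\sigma$ of $G$ is \emph{$k$-wise uniform} if $(\sigma(i))_{i\in I}$ and $(\pi(i))_{i\in I}$ have the same law whenever $|I|\le k$. A function on $G$ has \emph{degree at most $k$} if it is a sum of functions that each depend on at most $k$ of the values $g(i)$. Such a function has the same mean under $\sigma$ and $\pi$. Probabilities and expectations of functions on $G$ refer to $\pi$ unless $\sigma$ is shown. We write
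\[
\Psi(p)=p\sqrt{\log(e/p)},\qquad \Psi(0)=0,
\]
which is continuous and increasing on $[0,1]$.

Dependence is handled by the following inequality, due to \citet{cll06} for single coordinates and extended to blocks by \citet{bclm11}. Their semigroup proof is reproduced for the stratified case in the Supplementary Material.

\begin{lemma}
\label{product}
If $f_1,\dots,f_m\ge0$ depend on pairwise disjoint sets of the values $\pi(i)$, then $\E\prod_l f_l\le\prod_l(\E f_l^2)^{1/2}$.
\end{lemma}

Since $e^{-2y}\le1-0.8y$ on $[0,1]$, functions $Y_l\in[0,1]$ of disjoint sets of coordinates satisfy
\begin{equation}
\label{lower}
\E\exp\Big(-\sum_lY_l\Big)\le\exp\Big(-0.4\sum_l\E Y_l\Big).
\end{equation}

Adding a constant to a row or column of the array only shifts $S$. We therefore measure the array through its interactions,
\[
D(i,i';j,j')=a_{ij}+a_{i'j'}-a_{ij'}-a_{i'j},
\]
and define their truncated size at scale $L>0$ by
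\[
Q(L)=\sum_{h=1}^H\frac1{n_h^3}\sum_{i,i',j,j'\in U_h}\min\Big\{1,\frac{D(i,i';j,j')^2}{L^2}\Big\}.
\]
An upper bound on $Q(L)$ will make $\sigma$ and $\pi$ agree on functions that are smooth at scale $L$. A lower bound will show that an interval of length comparable to $L$ carries a small share of the tail. We then choose $L$ so that both apply.

\subsection{Smooth functions}
\label{smooth}

We separate the array into small entries, treated by Taylor expansion, and large entries, treated by inclusion--exclusion. Smoothing followed by Taylor expansion is the method of \citet{dkn10}, and \citet{gkm18} prove a related estimate for products of independent variables with small total variance. The sizes of the large entries never enter our bound, which is why no moment condition is needed.

\begin{lemma}
\label{smoothlemma}
There is an absolute constant $c_1>0$ with the following property. Let $k\ge4$, let $\sigma$ be $k$-wise uniform, and suppose $Q(1)\le c_1k$. If $\varphi$ and all its derivatives are bounded by $1$ in absolute value, then
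\[
|\E\varphi(S(\sigma))-\E\varphi(S(\pi))|\le18\cdot2^{-k/8}.
\]
If, in addition, no interaction has $0<|D|\le1$, the bound holds for every $\varphi$ with $|\varphi|\le1$.
\end{lemma}

\begin{proof}
In each stratum choose the cell $(i',j')$ that minimizes $\sum_{i,j}\min\{1,D(i,i';j,j')^2\}$, and put $b_{ij}=D(i,i';j,j')$. Then $S(g)-\sum_ib_{i,g(i)}$ is constant, and
\[
\sum_h\frac1{n_h}\sum_{i,j\in U_h}\min\{1,b_{ij}^2\}\le Q(1).
\]
Call a cell large if $|b_{ij}|>1$. Let $\mathcal A(g)$ be the set of large cells of the form $(i,g(i))$. Let $N_i$ indicate that $(i,g(i))$ is large, and put $N=\sum_iN_i$. Let $T_i$ be $(1-N_i)b_{i,g(i)}$ minus its mean under $\pi$, and put $T=\sum_iT_i$. We have
\begin{equation}
\label{split}
S=B(\mathcal A)+T,\qquad \E T_i=0,\qquad |T_i|\le2,\qquad \sum_i(\E N_i+\E T_i^2)\le Q(1),
\end{equation}
where $B(J)$ is a fixed constant plus $\sum_{(i,j)\in J}b_{ij}$.

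Let $r=\lfloor k/4\rfloor$. For a function $\chi$ of sets of large cells with $|\chi|\le1$, define
\[
\chi_{<r}(\mathcal A)=\sum_{J\subseteq\mathcal A,\ |J|<r}\ \sum_{J'\subseteq J}(-1)^{|J\setminus J'|}\chi(J').
\]
As a function of $g$, this has degree less than $r$. It equals $\chi(\mathcal A)$ when $N<r$, by M\"obius inversion. When $N\ge r$, the difference is at most $1+\sum_{j<r}2^j\binom Nj$, and $\binom Nj\le\binom Nr\binom rj$. In both cases,
\[
|\chi(\mathcal A)-\chi_{<r}(\mathcal A)|\le3^r\binom Nr .
\]
The function
\[
P=\sum_{l<r}(\varphi^{(l)}\circ B)_{<r}(\mathcal A)\,\frac{T^l}{l!}
\]
has degree at most $2r$. Taylor's theorem gives, at every point of $G$,
\begin{equation}
\label{remainder}
|\varphi(S)-P|\le\frac{|T|^r}{r!}+\sum_{l<r}3^r\binom Nr\frac{|T|^l}{l!}.
\end{equation}

The square of each term on the right has degree at most $4r\le k$. By Cauchy--Schwarz, the mean of that term under either $\sigma$ or $\pi$ is at most its $L^2$ norm under $\pi$. Now
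\[
\frac{|T|^l}{l!}\le2^{-l}e^{2|T|},\qquad 3^r\binom Nr\le2^{-r}7^N .
\]
Thus the mean of \eqref{remainder} under either law is at most $3\cdot2^{-r}\{\E(49^Ne^{4|T|})\}^{1/2}$. By Lemma~\ref{product} and \eqref{split},
\[
\E(49^Ne^{4|T|})\le\sum_{\pm}\prod_i\big\{\E(49^{2N_i}e^{\pm8T_i})\big\}^{1/2}\le2e^{2C_1Q(1)}
\]
for an absolute constant $C_1$. The last step uses
\[
\E(49^{2N_i}e^{\pm8T_i})\le1+e^{16}\E T_i^2+49^2e^{16}\E N_i .
\]
Since $P$ has the same mean under both laws, the difference in the lemma is at most $9\cdot2^{-r}e^{C_1Q(1)}$. Taking $c_1=(\log2)/(8C_1)$ proves the first claim.

Under the additional condition, every nonzero $b_{ij}$ is large and $T=0$. The same argument with $P=(\varphi\circ B)_{<r}(\mathcal A)$ uses no derivatives.
\end{proof}

\subsection{Local tail probabilities}
\label{local}

Write $F(y)=\Prob(S(\pi)>y)$. Anticoncentration for permutation sums has been studied recently by \citet{bbdv26} and \citet{hpz26}. For relative error we need a bound on the mass of an interval in terms of $F$ itself. Inequalities of this type for independent signs are due to \citet{dl08} and \citet{kk19}. We obtain one for permutations by forming disjoint batches of transpositions and applying the argument behind the level-one inequality \citep{talagrand96}.

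\begin{lemma}
\label{locallemma}
If $Q(1)=M\ge21$, then for every $y$,
\[
F(y)-F(y+1/4)\le\frac{2000}{\sqrt M}\,\Psi(F(y))+e^{-M/3500}.
\]
\end{lemma}

\begin{proof}
{\bf Pairs:} Form $\lfloor n_h/2\rfloor$ disjoint pairs $\{i_l,i_l'\}$ in each stratum, and let
\[
u_l=D(i_l,i_l';\pi(i_l),\pi(i_l')).
\]
Exchanging the two values of $\pi$ on pair $l$ subtracts $u_l$ from $S$, changes the sign of $u_l$, and leaves the other $u$'s unchanged. Hence, given their absolute values, the nonzero $u_l$ have independent fair signs.

Note that $D$ vanishes when $i=i'$ or $j=j'$. If the pairs are chosen uniformly at random, the average of $\sum_l\E\min\{1,u_l^2\}$ is therefore
\[
\sum_{h:\,n_h\ge2}\frac{\lfloor n_h/2\rfloor}{n_h^2(n_h-1)^2}\sum_{i,i',j,j'\in U_h}\min\{1,D(i,i';j,j')^2\}\ge\frac M3 .
\]
Fix a pairing for which the sum is at least $M/3$.

{\bf Batches:} Group the pairs greedily into disjoint batches, each having $\sum_l\E\min\{1,u_l^2\}\in[1,2)$, until the unused pairs contribute less than $1$. The number of batches is $m\ge(M/3-1)/2\ge M/7$. For a batch $\beta$, let $\tau_\beta$ be the product of its transpositions and put
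\[
W_\beta=\sum_{l\in\beta}u_l=S(\pi)-S(\pi\tau_\beta).
\]
By \eqref{lower} and Markov's inequality, $\sum_{l\in\beta}u_l^2>1/4$ with probability at least $1-e^{-0.15}$. Given the $|u_l|$, the fourth moment of $W_\beta$ is at most three times its squared variance. The Paley--Zygmund inequality then gives $W_\beta^2\ge\frac14\sum_{l\in\beta}u_l^2$ with conditional probability at least $3/16$. By symmetry,
\[
\Prob(W_\beta\ge1/4)\ge\tfrac12\cdot\tfrac3{16}(1-e^{-0.15})>\tfrac1{100}.
\]
Let $R$ count the batches with $W_\beta\ge1/4$. The batches involve disjoint coordinates, so \eqref{lower} yields
\begin{equation}
\label{many}
\Prob(R\le m/500)\le e^{-m/500}.
\end{equation}

{\bf Threshold crossings:} Let $A=\{g:S(g)>y\}$; we may assume $F(y)>0$. The substitution $\pi\mapsto\pi\tau_\beta$ on the event $W_\beta<0$ shows that
\[
\E\{\one_A\operatorname{sign}(W_\beta)\}=\E\big[\one\{W_\beta>0\}\{\one_A(\pi)-\one_A(\pi\tau_\beta)\}\big],
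\]
where $\operatorname{sign}(0)=0$. The integrand on the right is nonnegative. It equals $1$ when $y<S\le y+1/4$ and $W_\beta\ge1/4$. Put $Z=\sum_\beta\operatorname{sign}(W_\beta)$. Summing over batches and using \eqref{many}, we obtain
\[
\E(\one_AZ)\ge\frac m{500}\big\{F(y)-F(y+1/4)-e^{-m/500}\big\}.
\]
Given all the $|W_\beta|$, the variable $Z$ is a sum of at most $m$ independent fair signs. Jensen's inequality gives
\[
\exp\{\lambda\E(Z\mid A)\}\le\E(e^{\lambda Z}\mid A)\le e^{\lambda^2m/2}/F(y),\qquad\lambda>0 .
\]
Optimizing over $\lambda$ shows that $\E(\one_AZ)\le\sqrt{2m}\,\Psi(F(y))$. The two bounds prove the lemma, since $m\ge M/7$ and $500\sqrt{14}<2000$.
\end{proof}

\subsection{Comparison of tail probabilities}
\label{comparison}

It remains to replace the indicator of a tail by a smooth function. Probability mass can grow exponentially as one moves from the threshold toward the center, so the smoothing kernel must decay quickly enough to offset that growth. We use a product of sinc functions, following the classical construction of \citet{ingham34}.

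\begin{theorem}
\label{main}
There are absolute constants $C,c>0$ for which the following holds. Suppose that\\
(R.1) $S(g)=\sum_ia_{i,g(i)}$ for an arbitrary real array and an arbitrary stratification;\\
(R.2) $\sigma$ is $k$-wise uniform, with $k\ge2$.\\
Then, for every $x$ and $p=\Prob(S(\pi)>x)$,
\begin{equation}
\label{bound}
\big|\Prob(S(\sigma)>x)-p\big|\le Cp\sqrt{\frac{\log(e/p)}k}+C\exp\Big(-\frac{ck}{\log^2k}\Big).
\end{equation}
In particular, the Kolmogorov distance between $S(\sigma)$ and $S(\pi)$ is $O(k^{-1/2})$.
\end{theorem}

Because $S$ takes finitely many values, the same bound holds for $\{S\ge x\}$. Changing the sign of the array gives lower tails.

\begin{proof}
We may assume $k\ge k_0$ for an absolute constant $k_0$, since smaller values are covered by enlarging $C$. Put $M=c_1k$.

{\bf 1. Scale:} Suppose that $Q(L)<M$ for all $L>0$. Divide the array and $x$ by a positive number smaller than every nonzero $|D|$. The second part of Lemma~\ref{smoothlemma} applies to the tail indicator and proves \eqref{bound}.

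Otherwise $Q(L)=M$ for some $L$, because $Q$ is continuous and tends to zero at infinity. After dividing the array and $x$ by $L$, we have $Q(1)=M$. Both Lemma~\ref{smoothlemma} and Lemma~\ref{locallemma} are now available.

{\bf 2. Mass near the threshold:} Define
\[
q_0=\exp(-c_2k/\log^2k),\qquad q=\max(p,q_0),\qquad \ell=\log(e/q),\qquad \kappa=4000\sqrt{\ell/M}.
\]
Since $1\le\ell\le1+c_2k/\log^2k$, we can choose the absolute constant $c_2$ small, and then $k_0$ large, so that
\begin{equation}
\label{conditions}
M\ge21,\qquad \kappa(1+\log\lceil\ell\rceil)\le\frac1{32e},\qquad e^{-M/3500}\le\frac{q_0}{\sqrt M},\qquad 2^{-k/8}\le q_0 .
\end{equation}
Let $\bar F(y)=\max\{F(y),q\}$. Then $\Psi(F(y))\le\Psi(\bar F(y))\le\sqrt\ell\,\bar F(y)$, so Lemma~\ref{locallemma} gives
\[
\bar F(y)-\bar F(y+1/4)\le F(y)-F(y+1/4)\le\kappa\bar F(y).
\]
As $\kappa\le1/2$, it follows that $\bar F(y)\le e^{2\kappa}\bar F(y+1/4)$. Also $\bar F$ is nonincreasing, $\bar F(x)=q$, and $\bar F\le1\le qe^\ell$. For every integer $j$, we conclude that
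\begin{equation}
\label{intervals}
\Prob\Big(\frac j4<S-x\le\frac{j+1}4\Big)\le\kappa q\exp\{\min(2\kappa|j|,\ell)\}.
\end{equation}
Introduce the weight
\[
v(s)=(1+|s|)^2\exp\{\min(8\kappa|s|,\ell)\}.
\]
It increases with $|s|$, and it satisfies $v(s+t)\le v(s)v(t)$ and $v(1/4)\le2$. Thus $1/v(s)\le2/v(j/4)$ for $j/4<s\le(j+1)/4$. Summing \eqref{intervals} yields
\begin{equation}
\label{weighted}
\E\frac1{v(S-x)}\le2\kappa q\sum_{j\in\mathbb Z}(1+|j|/4)^{-2}\le18\kappa q .
\end{equation}

{\bf 3. Kernel:} With $\sinc u=(\sin u)/u$, let
\[
\rho(s)=\sinc^4(s/8)\prod_{j=1}^{\lceil\ell\rceil}\sinc^2(8e\kappa s/j).
\]
The frequencies of the factors, counted with multiplicity, sum to at most
\[
\tfrac12+16e\kappa(1+\log\lceil\ell\rceil)\le1 .
\]
Hence the Fourier transform of $\rho$ is supported in $[-1,1]$. The inequality $\sinc u\ge1-u^2/6$ also gives $\rho\ge5/6$ on $[-1,1]$, so $\int\rho\ge1$. The $j$th factor in the product is at most $e^{-2}$ when $j\le8\kappa|s|$. Therefore
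\[
\rho(s)\le e\,\sinc^4(s/8)\exp\{-\min(8\kappa|s|,\ell)\}.
\]
A random variable $\xi$ with density proportional to $\rho$ thus satisfies
\[
\E v(\xi)\le C_2:=e\int(1+|s|)^2\sinc^4(s/8)\,ds<\infty .
\]

{\bf 4. Smoothing:} Define
\[
\varphi_1(s)=\Prob(s-\xi>x),\qquad \varphi_2(s)=\E\frac1{v(s-x-\xi)}.
\]
Both functions take values in $[0,1]$ and have spectrum in $[-1,1]$. Bernstein's inequality states that a bounded function with spectrum in $[-1,1]$ is smooth and has $\|\varphi'\|_\infty\le\|\varphi\|_\infty$ \citep[Chapter 11]{boas54}. Iterating it shows that Lemma~\ref{smoothlemma} applies to both.

Submultiplicativity of $v$ gives
\[
\frac1{v(s-x)v(\xi)}\le\frac1{v(s-x-\xi)}\le\frac{v(\xi)}{v(s-x)}.
\]
Taking expectations, with Jensen's inequality on the left, we get
\[
\frac1{C_2v(s-x)}\le\varphi_2(s)\le\frac{C_2}{v(s-x)}.
\]
By Markov's inequality,
\[
|\one\{s>x\}-\varphi_1(s)|\le\Prob(|\xi|\ge|s-x|)\le\frac{C_2}{v(s-x)}\le C_2^2\varphi_2(s).
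\]
Apply this bound at $S(\sigma)$ and at $S(\pi)$, and then use Lemma~\ref{smoothlemma} and \eqref{weighted}:
\begin{align*}
|\Prob(S(\sigma)>x)-p|&\le18(1+C_2^2)2^{-k/8}+2C_2^2\,\E\varphi_2(S(\pi))\\
&\le18(1+C_2^2)q_0+36C_2^3\,\kappa q .
\end{align*}
If $q=p$, then $\kappa q=4000\Psi(p)/\sqrt{c_1k}$. If $q=q_0$, then $\kappa q\le q_0$. This proves \eqref{bound}.
\end{proof}

\section{Sharpness studies}
\label{sharp}

We assess the two terms of \eqref{bound} with exact examples.

\subsection{The leading term}

The first example tilts the uniform law by a parity. The tilt is switched off on an exceptional set, which makes the new law exactly $k$-wise uniform.

\begin{theorem}
\label{lowerbound}
There are absolute constants $c'>0$ and $k_1$ with the following property. For $k\ge k_1$ and a single stratum of size $n\ge16k$, there are a zero--one array and a $k$-wise uniform $\sigma$ such that:\\
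(a) the Kolmogorov distance between $S(\sigma)$ and $S(\pi)$ is at least $c'/\sqrt k$;\\
(b) for every integer $x$ with $p=\Prob(S(\pi)\ge x)\in[e^{-k/2},1/4]$, the probabilities under $\sigma$ and $\pi$ of at least one of the events $\{S\ge x\}$ and $\{S>x\}$ differ by at least $c'\Psi(p)/\sqrt k$.
\end{theorem}

\begin{proof}
Let $m=8k$ and mark the labels $j\le\lfloor n/2\rfloor$. Let $S(g)$ count the $l\le m$ for which $g(2l-1)$ is marked. Call the pair $\{2l-1,2l\}$, $l\le m$, mixed if exactly one of its two labels is marked, and let $Y$ count the mixed pairs. Each pair is mixed with probability at least $1/2$. By \eqref{lower}, $\Prob(Y\le k)\le e^{-0.6k}$.

Put $w=(-1)^S\one\{Y>k\}$, and let $f$ depend on at most $k$ coordinates. Divide $G$ into orbits under exchanges of labels within the $m$ pairs. The set of mixed pairs is constant on an orbit. If $Y>k$, some mixed pair avoids the coordinates of $f$. Exchanging its labels preserves $f$ and changes the sign of $w$. Hence $wf$ sums to zero on every orbit. It follows that $1+w$ is the density of a $k$-wise uniform $\sigma$, and
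\begin{equation}
\label{atom}
|\Prob(S(\sigma)=x)-\Prob(S(\pi)=x)|=\Prob(S=x,\,Y>k)\ge\Prob(S=x)-e^{-0.6k}.
\end{equation}
One of the two tails at $x$ must have at least half this discrepancy.

Under $\pi$, the statistic is hypergeometric with variance at most $m/4$. By Chebyshev's inequality it has an atom of size at least a constant times $m^{-1/2}$. This proves (a).

For (b), put $\ell=\log(e/p)$ and $x_0=\lceil\E S-\sqrt m\rceil$. Chebyshev's inequality gives $\Prob(S\ge x_0)\ge3/4$, so $x>x_0$. The bound $\Prob(S\ge\E S+t)\le e^{-2t^2/m}$ for sampling without replacement \citep{hoeffding63} gives $x-x_0\le2\sqrt{m\ell}$. The hypergeometric law is log-concave, so its hazard $\lambda(y)=\Prob(S=y)/\Prob(S\ge y)$ is nondecreasing. Thus
\[
p=\Prob(S\ge x_0)\prod_{y=x_0}^{x-1}\{1-\lambda(y)\}\ge\tfrac34\{1-\lambda(x)\}^{2\sqrt{m\ell}}.
\]
If $\lambda(x)\le1/2$, this implies $4\lambda(x)\sqrt{m\ell}\ge\log\{3/(4p)\}\ge\ell/3$, and hence $\lambda(x)\ge\sqrt{\ell/m}/12$. The last inequality also holds if $\lambda(x)>1/2$, because $\ell\le m$. Therefore $\Prob(S=x)\ge\Psi(p)/(12\sqrt m)$. For $p\ge e^{-k/2}$ and large $k$, this exceeds $2e^{-0.6k}$, and \eqref{atom} proves (b).
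\end{proof}

\subsection{The additive term}
\label{additive}

Some additive term is unavoidable. Take $10k$ strata of size two and identify $G$ with $\mathbb F_2^{10k}$. By the Gilbert--Varshamov bound, there is a binary linear code of length $10k$, dimension at least $5k$ and minimum distance greater than $k$. A uniform element $\sigma$ of its dual code is $k$-wise uniform, and it equals the identity with probability at least $2^{-5k}$.

Let $S$ count fixed points. The event that $S$ is maximal has probability $2^{-10k}$ under $\pi$ and at least $2^{-5k}$ under $\sigma$. The second term in \eqref{bound} therefore cannot be replaced by $o(2^{-5k})$.

\section{Application}
\label{application}

Suppose that a permutation $p$-value is computed from a $k$-wise uniform reference distribution. An additive bound of order $k^{-1/2}$ would require $k$ of order $(\varepsilon\alpha)^{-2}$ to certify relative error $\varepsilon$ at level $\alpha$. Theorem~\ref{main} makes the dependence on $\alpha$ nearly logarithmic.

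\begin{corollary}
\label{pvalues}
There is an absolute constant $C'$ such that, for $\alpha,\varepsilon\in(0,1/2]$, $\ell=\log(e/\alpha)$ and
\[
k\ge C'\ell\{\varepsilon^{-2}+\log^2(e\ell)\},
\]
every $k$-wise uniform $\sigma$, every array and every $x$ satisfy
\[
|\Prob(S(\sigma)\ge x)-\Prob(S(\pi)\ge x)|\le\varepsilon\max\{\Prob(S(\pi)\ge x),\alpha\}.
\]
\end{corollary}

\begin{proof}
Monotonicity gives $\Psi(p)\le\sqrt\ell\max(p,\alpha)$. For large $C'$, the first term of \eqref{bound} is thus at most $\varepsilon\max(p,\alpha)/2$. The two lower bounds on $k$ also give $ck/\log^2k\ge\ell+\log(2C/\varepsilon)$, so the second term is at most $\varepsilon\alpha/2$.
\end{proof}

One reference distribution works for all arrays simultaneously. The same result covers restricted randomization. Consider an experiment with any number of arms and fixed arm sizes in each stratum. Suppose that the assignments $Z_i$ of any $k$ units have the same joint law as under stratified complete randomization. Reserve a set of labels for each arm in each stratum, and distribute them uniformly among the units assigned to that arm, independently across arms and strata. The resulting permutation is $k$-wise uniform, and every statistic $\sum_iy_i(Z_i)$ has the form $S$.

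Consequently, with $k$ as in Corollary~\ref{pvalues}, a one-sided test based on such a statistic and calibrated at level $\alpha$ for complete randomization has size at most $(1+\varepsilon)\alpha$. Moreover, if $k\to\infty$ at any rate, every limit law of a fixed-dimensional vector of such statistics carries over to the restricted design. This follows from Theorem~\ref{main} and the Cram\'er--Wold device.

Using one unit from each stratum gives a statement about independent variables. The reduction is in the Supplementary Material.

\begin{corollary}
\label{independent}
Let $X_1,\dots,X_H$ be $k$-wise independent real random variables, $k\ge2$, and let $X_1^*,\dots,X_H^*$ be independent with the same marginal laws. Then \eqref{bound} holds with $\sum_hX_h$ and $\sum_hX_h^*$ in place of $S(\sigma)$ and $S(\pi)$. No moments are assumed.
\end{corollary}

\section{Discussion}
\label{discussion}

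The joint placement of any $k$ units determines the distribution function of every linear permutation statistic within order $k^{-1/2}$. It determines a tail probability $p$ with relative error of order $\sqrt{\log(e/p)/k}$, provided that $\log(1/p)$ is at most a small multiple of $k/\log^2k$. Theorem~\ref{lowerbound} shows that neither order can be improved in general.

Several questions remain. First, we have not shown that the additive term can be reduced to $e^{-ck}$, which would match Section~\ref{additive}. The logarithms arise only from the harmonic sum in the bandwidth of the kernel. Second, our constants are large, so the results give orders of magnitude and not a practical choice of $k$. Third, the lower bound assumes $n\ge16k$, and the worst error for $k$ close to $n$ is not determined here. Last, statistics indexed by pairs of units, such as the Mantel statistic, fall outside the theorem. For them, disjoint exchanges no longer act additively, and both the decomposition of Section~\ref{smooth} and the local bound of Section~\ref{local} would need replacements.

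\section*{Supplementary Material}
\appendix

\section{Proof of Lemma~\ref{product}}

By continuity, assume that every $f_l$ is positive. Let $f_l$ depend on the coordinates in $I_l$, and define
\[
\mathcal Lu(g)=\sum_\tau\{u(g\tau)-u(g)\},
\]
where $\tau$ ranges over transpositions within strata. This set is invariant under conjugation, so also $\mathcal Lu(g)=\sum_\tau\{u(\tau g)-u(g)\}$. The second form shows that $\mathcal L$ preserves functions of $(g(i))_{i\in I_l}$. Hence $u_l=e^{t\mathcal L}(f_l^2)$ is positive and depends only on those coordinates.

Put $V=\prod_lu_l^{1/2}$ and $r_{l,\tau}(g)=\{u_l(g\tau)/u_l(g)\}^{1/2}$. A transposition meets at most two of the sets $I_l$, so at most two of these ratios differ from $1$. The inequality $(r^2+s^2)/2\ge rs$ then gives
\[
\frac d{dt}\E V=\sum_\tau\E\Big[V\sum_l\frac{r_{l,\tau}^2-1}2\Big]\ge\sum_\tau\E\Big[V\Big(\prod_lr_{l,\tau}-1\Big)\Big]=\sum_\tau\E\{V(\pi\tau)-V(\pi)\}=0 .
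\]
At $t=0$, we have $\E V=\E\prod_lf_l$. The transpositions generate $G$, so $u_l\to\E f_l^2$ as $t\to\infty$. This proves the lemma. \qed

\section{Proof of Corollary~\ref{independent}}

Let $F_h$ be the distribution function of $X_h$. Take independent uniform variables $\eta_h$ on $(0,1)$, independent of the $X$'s, and put
\[
V_h=F_h(X_h-)+\eta_h\{F_h(X_h)-F_h(X_h-)\}.
\]
The $V_h$ are uniform and $k$-wise independent, and $X_h=F_h^{-1}(V_h)$ almost surely.

For an integer $n$, let stratum $h$ be a copy of $\{1,\dots,n\}$. Set $a_{1j}=F_h^{-1}\{(j-1/2)/n\}$ there, with all other rows zero. Given the $V$'s, draw the permutations of the strata independently and uniformly subject to $\sigma_h(1)=\lceil nV_h\rceil$. Any $k$ of them are independent and uniform, so Theorem~\ref{main} applies.

Quantile functions are continuous almost everywhere. As $n\to\infty$, therefore, $S(\sigma)$ and $S(\pi)$ converge in law to $\sum_hX_h$ and $\sum_hX_h^*$. The bound \eqref{bound} passes to the limit at common continuity points of the two distribution functions. Right continuity and the continuity of $\Psi$ extend it to every $x$. \qed

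\end{document}
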